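# Uniqueness of the continuation beyond blow-up in the planar fully parabolic Keller–Segel system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Neumann problem for
$$u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau v_t=\Delta v-v+u$$
in smooth bounded planar domains. In the first part, we show that a solution which blows up in finite time has at most one mass-preserving continuation that is classical outside finitely many resting point masses with right-continuous weights. In the second part, we show that this continuation always exists and is global. Neither result needs symmetry or a restriction on the mass or on $\tau>0$. The weights turn out to be nondecreasing and at least $8\pi$ ($4\pi$ on the boundary). We also explain why the point masses should rest: our solution has square integrable $v_t$ locally outside a countable closed set of times, and this property excludes any absolutely continuous motion of a point mass.

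**AMS Classification (2020):** 35A02 (primary); 35B44, 35B60, 35K55, 35R06, 92C17 (secondary)

## 1 Introduction

### 1.1 Part I: Uniqueness beyond blow-up

We ask what happens after blow-up in the Keller–Segel system [12]
$$
\begin{cases}
u_t=\Delta u-\nabla\cdot(u\nabla v)&\text{in }\Omega\times(0,\infty),\\
\tau v_t=\Delta v-v+u&\text{in }\Omega\times(0,\infty),\\
\partial_\nu u=\partial_\nu v=0&\text{on }\partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_0,\ v(\cdot,0)=v_0&\text{in }\Omega .
\end{cases}\tag{1.1}
$$
Throughout, $\Omega\subset\mathbb R^2$ is a smooth bounded domain, $\tau>0$, and
$$0\le u_0\in C^0(\overline\Omega),\qquad M:=\int_\Omega u_0>0,\qquad 0\le v_0\in W^{1,\infty}(\Omega).\tag{1.2}$$
The unique maximal classical solution is global if $M<4\pi$ [16], while in discs there are solutions which form a Dirac mass in finite time [10]. By [15], an isolated blow-up point $a$ carries at least the mass
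$$m_*(a):=8\pi\quad\text{if }a\in\Omega,\qquad m_*(a):=4\pi\quad\text{if }a\in\partial\Omega .$$

For the parabolic–elliptic simplification $\tau=0$, continuations with moving point masses were derived formally in [18] and constructed in [4, 14]. They depend on the regularization used to obtain them. For $\tau>0$ less is known. Radial solutions extend as renormalized solutions [20], and general solutions extend as supersolutions with a control on the mass [22]. Neither work asserts uniqueness. The uniqueness theory for measure data in [1], which builds on [6], concerns $\tau=0$ and atoms of mass below $8\pi$, so it does not cover the states produced by blow-up. We are not aware of any uniqueness result for (1.1) past a blow-up time.

To state ours, we let $G$ be the kernel of $\tau^{-1}e^{t(\Delta-1)/\tau}$ under Neumann conditions and write $J:=u\nabla v-\nabla u$.

**Definition 1.1.** Let $T_*\in(0,\infty]$. We call $(\mu,v)$ a *solution* of (1.1) on $[0,T_*)$ if the following holds.

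(i) $\mu$ is a weakly continuous family of nonnegative measures on $\overline\Omega$ with $\mu(0)=u_0\,dx$, and
$$v(t)=e^{t(\Delta-1)/\tau}v_0+\int_0^t\int_{\overline\Omega}G(t-s,\cdot,y)\,d\mu(s)(y)\,ds .$$

(ii) There are finitely many distinct points $a_i\in\overline\Omega$, times $T_i\in(0,T_*)$ and right-continuous functions $m_i\ge0$ on $[T_i,T_*)$ with $m_i(T_i)>0$ such that
$$\mu(t)=u(\cdot,t)\,dx+\sum_{T_i\le t}m_i(t)\,\delta_{a_i}.$$
Outside $S:=\bigcup_i\{a_i\}\times[T_i,T_*)$, the pair $(u,v)$ is continuous, is smooth for $t>0$, and solves (1.1) classically.

(iii) If $0<s<t<T_*$ and $\psi\in C^1(\overline\Omega)$ is constant near each $a_i$ with $T_i\le t$, then
$$\int\psi\,d\mu(t)-\int\psi\,d\mu(s)=\int_s^t\int_\Omega J\cdot\nabla\psi .\tag{1.3}$$

Thus the total mass is conserved, and a point mass changes only by exchange with its surroundings. Our main result is the following.

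**Theorem 1.2.** *Assume (1.2). For each $T_*\in(0,\infty]$, problem (1.1) has at most one solution on $[0,T_*)$. For this solution, each $m_i$ is nondecreasing and $m_i\ge m_*(a_i)$.*

**Remark 1.3.** (i) The positions, the creation times and the weights of the point masses are not prescribed. They are determined by $(u_0,v_0)$.

(ii) No boundary condition is imposed at the $a_i$, and no energy inequality or blow-up rate is assumed.

The difficulty is that the state at a singular time is large and scaling critical. The drift $\nabla v$ is of size $|x-a|^{-1}+(t-T)^{-1/2}$, with constants that cannot be made small. We argue by duality. Near a point mass the drift points inward so strongly that dual solutions are quadratically flat there. This is the mechanism which makes a Bessel process of negative dimension stick at the origin; compare [5]. The duality estimate then still diverges logarithmically as $t\searrow T$. We remove this divergence by a contraction argument adapted from the proof of Harris' theorem in [7].

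### 1.2 Part II: Global existence, and why the point masses rest

The class in Theorem 1.2 is large enough to continue every solution.

**Theorem 1.4.** *Assume (1.2). Then (1.1) has a solution on $[0,\infty)$. It is unique and has at most $M/(4\pi)$ point masses.*

The proof has to show that only finitely many new singular points appear at any time. For the first blow-up time, [15] obtains this when the free energy is bounded below or the solution is radial; see [9, 11] for recent accounts. We need a local version without these assumptions, valid in the presence of earlier point masses. As in [19], we bound the energy in terms of its dissipation.

Our last theorem motivates Definition 1.1. The free energy of (1.1) dissipates $\tau\int v_t^2$, and a moving point mass would produce $|v_t|\sim|x-a(t)|^{-1}$, which is not in $L^2$. A similar logarithmic friction slows down Ginzburg–Landau vortices [2].

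**Theorem 1.5.** *(i) For the solution from Theorem 1.4, there is a countable closed set of times outside of which, locally uniformly in time, $J\in L^{5/4}(\Omega)$ and $v_t\in L^2(\Omega)$. Between these times, (1.3) holds for all $\psi\in C^1(\overline\Omega)$.*

*(ii) Let $I$ be an interval and $\mu$ a weakly continuous family of nonnegative measures on $\overline\Omega$. Let $v\in H^1(I;L^2(\Omega))$ be a very weak solution of the Neumann problem for $\tau v_t=\Delta v-v+\mu$. If $a\colon I\to\overline\Omega$ is absolutely continuous and $t\mapsto\mu(t)(\{a(t)\})$ is positive and right-continuous, then $a$ is constant.*

**Remark 1.6.** Uniqueness is asserted within Definition 1.1. We do not prove that solutions of regularized models converge to our solution, nor that it depends continuously on the data.

## 2 Preliminaries

Near $t=0$, every solution is the classical one. After a small shift of the initial time, we may therefore assume that it is smooth and positive up to $t=0$. By the strong maximum principle, $u>0$ outside $S$. We fix a finite time horizon and let constants depend on it, on $\Omega$, on $\tau$ and on the data. We write $B_r(x):=\{y\in\overline\Omega:|y-x|<r\}$ and $Q_r(x,t):=B_r(x)\times(t-r^2,t]$. Standard linear parabolic theory [13] is used freely.

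### 2.1 Potentials and ε-regularity

We start from the Gaussian bounds $|\nabla_x^kG(t,x,y)|\le Ct^{-1-k/2}e^{-c|x-y|^2/t}$ for $k\le2$.

**Lemma 2.1.** *Let $w(t)=\int_0^t\int G(t-s,\cdot,y)\,d\sigma_s(y)\,ds$, where the $\sigma_s$ are signed measures of total variation at most $N$.*

*(i) $\|w(t)\|_{L^q}\le CNq$ for $q\ge1$, and $\|\nabla w(t)\|_{L^q}\le CN/(2-q)$ for $1\le q<2$.*

*(ii) $\int_\Omega g|\nabla w(t)|\le CN\|g\|_{L^1}^{1/2}\|g\|_{L^\infty}^{1/2}$ for $g\ge0$.*

*(iii) If $\sigma$ equals a function $g$ in $Q_r(x,t)$, then*
$$|\nabla w(x,t)|\le C\big(Nr^{-1}+r\|g\|_\infty\big),\qquad |\nabla^2w(x,t)|\le C\big(Nr^{-2}+\|g\|_\infty+r\|\nabla g\|_\infty\big).$$

*Proof.* For (i), integrate $\|\nabla^kG(s,\cdot,y)\|_{L^q}\le Cs^{-1-k/2+1/q}$ in $s$. For (ii), integrate $\int g|\nabla G(s,\cdot,y)|\le C\min\{s^{-1/2}\|g\|_{L^\infty},s^{-3/2}\|g\|_{L^1}\}$. For (iii), split $\sigma$ with a cutoff supported in $Q_r(x,t)$ and use $\int\nabla_x^2G\,dy=0$ for the inner part. ∎

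By a *potential* we mean such a $w$ with $\sigma\ge0$ and $N\le M$, possibly plus $e^{t(\Delta-1)/\tau}v_0$.

**Lemma 2.2.** *There is $\varepsilon_0>0$ with the following property for all small $r$. Let $v$ be a potential whose source in $Q_r$ is a smooth function $u\ge0$. Suppose that $u_t=\nabla\cdot(\nabla u-u(\nabla v+b))$ in $Q_r$, with no flux through $\partial\Omega$ and $|b|\le1/r$. If $\int_{B_r}u\le\varepsilon\le\varepsilon_0$ at all times of $Q_r$, then*
$$u\le C\varepsilon r^{-2},\qquad|\nabla v|\le Cr^{-1}\qquad\text{in }Q_{r/2}.$$
*If $b=0$, then also $|\nabla u|\le C\varepsilon r^{-3}$ and $|\nabla^2v|\le Cr^{-2}$ there.*

*Proof.* Suppose that $u\le4\rho^{-2}$ in some $Q_\rho(x',t')\subset Q_r$. Then $|\nabla v|\le C/\rho$ in $Q_{\rho/2}(x',t')$ by Lemma 2.1(iii), and the local maximum estimate for the linear equation gives $u(x',t')\le C\varepsilon\rho^{-2}$. We choose $\varepsilon_0$ with $C\varepsilon_0<1$.

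Let $\delta$ be the parabolic distance to the parabolic boundary of $Q_r$. If $\delta^2u$ had a maximum larger than $4$ at $(x',t')$, the previous step with $\rho=u(x',t')^{-1/2}$ would give $u(x',t')<u(x',t')$. Hence $\delta^2u\le4$. The previous step with $\rho$ comparable to $r$ and Schauder estimates now give all claims. ∎

### 2.2 Charts and the local free energy

Each $x_0\in\overline\Omega$ has a neighbourhood that is mapped conformally, and smoothly up to the boundary, onto a disc or half disc centred at $0$. In the second case we reflect $u$ and $v$ evenly. We call the resulting full disc a *chart* centred at $x_0$, and we denote discs in charts by $D_r(x)$. We take charts of diameter less than $1$ in which the area factor $\omega$ is Lipschitz, with $\omega(0)=1$ and $\frac12\le\omega\le2$. In a chart, (1.1) reads
$$\omega u_t=-\nabla\cdot J,\qquad-\Delta v=\omega(u-p),\qquad J=u\nabla v-\nabla u,\qquad p:=\tau v_t+v .\tag{2.1}$$
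The mass density is $U:=\omega u$. Reflection doubles masses, so $m_*(x_0)$ always becomes $8\pi$. Radial functions satisfy the Neumann condition, and the bounds above change only by constant factors.

Given $0<\ell\le r$, let $D^0\subset\dots\subset D^4$ be concentric discs in a chart with radii $r+(j-2)\ell/4$, and let $\mathcal C:=D^4\setminus D^0$ be the *collar*. Let $\phi$ be a cutoff supported in $D^2$ with $\phi=1$ in $D^1$ and $|\nabla\phi|\le C/\ell$. We put
$$F:=\int\phi^2\Big[\omega\big(u\log u-u-uv+\tfrac12v^2\big)+\tfrac12|\nabla v|^2\Big],\qquad\mathcal D:=\int\phi^2\Big[\frac{|J|^2}{u}+\tau\omega v_t^2\Big].$$
If the solution is classical in $D^4$, then $F'+\mathcal D=\int((\log u-v)J-v_t\nabla v)\cdot\nabla\phi^2$. Hence
$$F'+\tfrac12\mathcal D\le C\ell^{-2}\int_{\mathcal C}\big(u\log^2u+uv^2+|\nabla v|^2\big).\tag{2.2}$$

When working with $F$, we set $U=0$ outside $D^4$ and define
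$$z:=-\tfrac1{2\pi}\log|\cdot|*U,\qquad h:=v-z .$$
Then $\Delta h=\omega p$ in $D^4$, and both $z$ and $h$ obey the bounds of Lemma 2.1(i) there. Integrating by parts,
$$\int\phi^2\big(\tfrac12|\nabla v|^2-Uv\big)=\int\phi^2\big(\tfrac12|\nabla h|^2-\tfrac12Uz\big)-\int\big(\tfrac z2+h\big)\nabla z\cdot\nabla\phi^2 .$$
Estimating the last term with the norms of $L^3$ and $L^{3/2}$, we obtain
$$F=\int\phi^2U\big(\log U-\tfrac z2\big)+\tfrac12\int\phi^2|\nabla h|^2+O(1/\ell).\tag{2.3}$$

This yields the local form of the mass bound from [15] that we need.

**Lemma 2.3.** *Let $(\mu,v)$ be a solution on $[0,T)$ such that $\mu(t)$ has a weak limit $\mu(T)$ as $t\nearrow T$. Suppose that $(u,v)$ is classical near $a$ for $t<T$, and smooth up to $t=T$ in a punctured neighbourhood of $a$. If $\mu(T)(\{a\})>0$, then $\mu(T)(\{a\})\ge m_*(a)$.*

*Proof.* Otherwise we can choose the discs around $a$ so small that $m:=\int U\le m'<8\pi$ for $t$ near $T$. The solution is bounded in the collar, so $F\le C$ by (2.2). The logarithmic Hardy–Littlewood–Sobolev inequality [3] states that
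$$\int U\log U+\frac2m\iint U(x)U(y)\log|x-y|\ge-m(1+\log\pi-\log m).$$
Thus $\frac12\int Uz\le\frac m{8\pi}\int U\log U+C$. By (2.3), $\int U\log U$ stays bounded, and so no atom can form at $a$. ∎

## 3 Estimates near the point masses

In this section and the next, we study a solution shortly after a given time $T$. We translate time so that $T=0$. Let $A$ be the set of those $a_i$ which are present at this time, and put $m_a:=\mu(0)(\{a\})$. We assume that $m_a\ge m_*(a)$ for $a\in A$, that no point mass is created in $(0,\theta]$, and that
$$\Big|\mu(t)-\sum_{a\in A}m_a\delta_a\Big|\big(B_R(y)\big)\le\eta\quad\text{for all }y\in\overline\Omega,\ t\in[0,\theta],\qquad\text{with }\theta\le R^2.\tag{3.1}$$
Here $\eta\le\eta_0$ and $R\le R_0$ are small. Constants may depend on $A$, but not on $\eta$, $R$ or $\theta$. Lemmata 3.1–3.3 do not use right-continuity of the weights.

We put $d(x):=\operatorname{dist}(x,A)$, with $d=\infty$ if $A=\emptyset$, and $\varrho:=\min\{d,\sqrt t\}$. By Lemma 2.2,
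$$u+\varrho|\nabla u|\le C\eta\varrho^{-2},\qquad|\nabla v|\le C\varrho^{-1}.\tag{3.2}$$
Our first observation is that the drift points inward near $A$.

**Lemma 3.1.** *If $\eta_0$ is small, there is $c_0\in(0,1)$ such that, in the chart centred at any $a\in A$,*
$$x\cdot\nabla v\le-3,\qquad|x|^2|\Delta v|\le\tfrac14\qquad\text{for }0<|x|\le c_0\sqrt t .\tag{3.3}$$

*Proof.* We split the source of $v$ into three parts and consider $|x|\le\sqrt t/4$.

The first part consists of all sources at negative times or outside $B_R(a)$, together with $v_0$. By Lemma 2.1(iii), it contributes $O(t^{-1/2})$ to $\nabla v$ and $O(t^{-1})$ to $\Delta v$.

The second part is $\mu-m_a\delta_a$ in $B_R(a)\times(0,t)$. By (3.1), (3.2) and Lemma 2.1(iii) with $r$ comparable to $|x|$, it contributes $O(\eta|x|^{-1})$ and $O(\eta|x|^{-2})$.

The third part generates $m_aG_\infty(\cdot,a)-m_a\int_t^\infty G(s,\cdot,a)\,ds$, where $G_\infty$ is the Neumann Green function of $1-\Delta$. The integral obeys the same bounds as the first part. In the chart, $m_aG_\infty$ has gradient $-\frac{\tilde m}{2\pi}\frac x{|x|^2}+O(1)$ with $\tilde m\ge8\pi$, and its Laplacian is $O(\log\frac1{|x|})$.

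Altogether, $x\cdot\nabla v\le-4+C(\eta+|x|/\sqrt t)$ and $|x|^2|\Delta v|\le C(\eta+|x|/\sqrt t)$. ∎

The inward drift removes cells from the vicinity of $A$, which improves (3.2).

**Lemma 3.2.** *We have $u+d|\nabla u|\le C\eta\,d^{-1/2}t^{-3/4}$ wherever $d\le\sqrt t$.*

*Proof.* In the chart centred at $a$, we have $\omega u_t=\mathcal Lu$ with $\mathcal Lu:=\Delta u-\nabla v\cdot\nabla u-u\Delta v$. Fix $t$. For $0<|x|\le c_0\sqrt{t/2}$ and times $\frac t2+s$ with $0\le s\le\frac t2$, let
$$W:=|x|^{-1/2}\big(|x|^2+\tfrac s4\big)^{-3/4}.$$
The function $\beta:=-x\cdot\nabla W/W$ takes values in $[\frac12,2]$ and is nondecreasing in $|x|$. By (3.3),
$$\mathcal LW\le\big(\beta^2-3\beta+\tfrac14\big)\frac W{|x|^2}\le-\frac W{|x|^2}\le\omega W_s .$$
The same computation with $\beta=\frac52$ gives $\mathcal L|x|^{-5/2}\le0$.

By (3.2), $u\le C\eta W$ at $s=0$ and on the outer boundary. For every $\sigma>0$, (3.2) also gives $u\le\sigma|x|^{-5/2}$ near $x=0$. Comparison on annuli yields $u\le C\eta W+\sigma|x|^{-5/2}$, and we let $\sigma\searrow0$. The gradient bound follows from local estimates at the scale $|x|$. Where $d$ is comparable to $\sqrt t$, the claim is contained in (3.2). ∎

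From now on, $\chi_\sigma$ denotes a standard cutoff which is radial in the charts centred at the points of $A$, vanishes in the discs $D_\sigma(0)$ and equals $1$ outside the discs $D_{2\sigma}(0)$.

**Lemma 3.3.** *For $a\in A$, the function $t\mapsto\mu(t)(\{a\})$ is nondecreasing in $(0,\theta]$.*

*Proof.* Let $\Theta$ be smooth, convex and nonincreasing, with $\Theta(0)=1$ and $\Theta=0$ in $[1,\infty)$. Fix $t_1>0$ and $\rho\le c_0\sqrt{t_1}$, and put $\psi:=\Theta(|x|^2/\rho^2)$. For $t\ge t_1$, (3.3) gives
$$\Delta\psi+\nabla v\cdot\nabla\psi=\rho^{-2}(4+2x\cdot\nabla v)\Theta'+4\rho^{-4}|x|^2\Theta''\ge0 .$$
For $1+(\psi-1)\chi_\sigma$, the same expression is bounded in $D_{2\sigma}(0)$ uniformly in $\sigma$. We insert this function into (1.3) and let $\sigma\searrow0$. It follows that $\int\psi\,d\mu(t)$ is nondecreasing for $t\ge t_1$. Finally, we let $\rho\searrow0$. ∎

The standing assumptions of this section are in fact automatic.

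**Lemma 3.4.** *For every solution, the $m_i$ are nondecreasing and $m_i\ge m_*(a_i)$. Moreover, $\mu$ is right-continuous in total variation. For each time and each $\eta>0$, (3.1) holds after that time for suitable $R$ and $\theta$.*

*Proof.* As $t\searrow T$, we have $u(t)\to u(T)$ almost everywhere. Mass conservation and right-continuity of the $m_i$ give $\int u(t)\to\int u(T)$. Hence $u(t)\to u(T)$ in $L^1(\Omega)$. This proves right-continuity in total variation and, by absolute continuity of the integral, (3.1).

Lemma 2.3 gives $m_i(T_i)\ge m_*(a_i)$. Let $T$ be the supremum of all times up to which every $m_i$ is nondecreasing, and suppose that $T<T_*$. Weak continuity of $\mu$ makes each $m_i$ upper semicontinuous, so monotonicity holds up to and including $T$. In particular, $m_i(T)\ge m_*(a_i)$ whenever $T_i\le T$. Lemma 3.3 and right-continuity then extend the monotonicity beyond $T$, a contradiction. ∎

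## 4 Uniqueness: proof of Theorem 1.2

We keep the setting of Section 3 and assume that $\theta$ is small, depending only on $A$ and the fixed quantities. For $t\le\theta$ and $f\in C^0(\overline\Omega)$, we consider the dual problem
$$
\begin{cases}
\varphi_s+\Delta\varphi+\nabla v\cdot\nabla\varphi=0&\text{in }(\Omega\setminus A)\times(0,t),\\
\partial_\nu\varphi=0&\text{on }(\partial\Omega\setminus A)\times(0,t),\\
\varphi(a,\cdot)=f(a)\ \text{ for }a\in A,\qquad\varphi(\cdot,t)=f .
\end{cases}\tag{4.1}
$$

### 4.1 Gradient estimates for the dual problem

**Lemma 4.1.** *Problem (4.1) has a unique solution that is continuous in $\overline\Omega\times(0,t]$. The operators $P_{s,t}f:=\varphi(\cdot,s)$ are linear, preserve order and constants, and satisfy $P_{s,s'}P_{s',t}=P_{s,t}$. In the chart centred at $a\in A$,*
$$|\varphi(x,s)-f(a)|\le\frac{|x|^2}{\rho^2}\sup_{D_\rho(0)\times[s,s+\rho^2]}|\varphi-f(a)|\quad\text{if }|x|\le\rho\le c_0\sqrt s\text{ and }s+\rho^2\le t.\tag{4.2}$$

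*Proof.* The maximum principle applies to continuous solutions, which gives uniqueness and the properties of $P_{s,t}$. By (3.3) and $\omega\le2$, both $|x|^2$ and $|x|^2+s'-s$ are supersolutions for $|x|\le c_0\sqrt s$ and times $s'\ge s$. The second one gives (4.2).

For existence, first let $f$ be smooth and constant near each $a\in A$, with $\partial_\nu f=0$. We remove the chart discs $D_\sigma(0)$ around $A$ and prescribe the values $f(a)$ on their boundaries. The resulting solutions are bounded by $\|f\|_\infty$. For $s\ge s_0>0$, the barrier $|x|^2$ shows that they differ from $f(a)$ by at most $C(f,s_0)|x|^2$ near $a$. A subsequence therefore converges to a continuous solution as $\sigma\searrow0$. General $f$ are treated by uniform approximation. ∎

Because the drift is large, the maximum principle alone gives no decay of oscillations as $s\searrow0$. The next lemma supplies it. Following [7], we use the seminorms
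$$[f]_r:=\sup_{x,y\in\overline\Omega}\frac{|f(x)-f(y)|}{1+\vartheta|x-y|/r}.$$

**Lemma 4.2.** *There are $\vartheta,c\in(0,1)$ and $C>0$ such that, whenever $4s\le\theta$ and $r=\sqrt s$,*
$$[P_{s,4s}f]_r\le(1-c)[f]_{2r}.$$
*Moreover, the oscillation of $P_{\cdot,4s}f$ in any set $B_r(x)\times[s,4s]$ is at most $C[f]_{2r}$.*

*Proof. Step 1.* We claim that, for all $x\in\overline\Omega$ and $s'\in[s,4s]$,
$$P_{s',4s}|\cdot-x|\le|\cdot-x|+C_1r.\tag{4.3}$$
Let $\psi_0:=e^{r^2\Delta}|\cdot-x|$. Near each $a\in A$, replace it by $\psi_0(a)+\chi_r(\psi_0-\psi_0(a))$. The resulting function $\psi$ satisfies the Neumann condition and
$$\big|\psi-|\cdot-x|\big|\le Cr,\qquad|\nabla\psi|\le C,\qquad|\Delta\psi|\le C/r .$$
It is locally constant where $d\le r/2$. By (3.2), $|\Delta\psi+\nabla v\cdot\nabla\psi|\le C/r$. Thus $\psi+Cr+C(4s-s')/r$ is a supersolution lying above the data, and (4.3) follows.

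*Step 2.* Let $L:=8C_1$. We claim that there is $c_1>0$ such that
$$|P_{s,4s}f(x)-P_{s,4s}f(y)|\le1-c_1\qquad\text{if }0\le f\le1\text{ and }|x-y|\le Lr.\tag{4.4}$$
Let $\varphi:=P_{\cdot,4s}f$. As we may replace $f$ by $1-f$, it suffices to bound $\varphi(x,s)$ and $\varphi(y,s)$ from below.

If $d(x)\ge2Lr$, we may assume $\varphi(x,2s)\ge\frac12$. The drift is bounded by $C/r$ in the relevant region, and the parabolic Harnack inequality gives the bound.

If some $a\in A$ satisfies $|x-a|<2Lr$, we may assume $f(a)\ge\frac12$. By (4.2) with $\rho=c_0r$, we have $\varphi\ge\frac14$ in $\overline{D_{\rho/4}(0)}\times[s,2s]$. Outside $D_{\rho/8}(0)$ the drift is bounded by $C/r$. A Harnack chain of bounded length, starting on $\partial D_{\rho/4}(0)$, gives the bound at all remaining points within distance $3Lr$ of $a$.

*Step 3.* Let $[f]_{2r}=1$, fix $x$, and put $k:=\inf\big(f+\frac\vartheta{2r}|\cdot-x|\big)$. Then
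$$-\tfrac\vartheta{2r}|\cdot-x|\le f-k\le1+\tfrac\vartheta{2r}|\cdot-x| .$$
Hence $f-k=f_1+f_2$ with continuous functions satisfying $0\le f_1\le1$ and $|f_2|\le\frac\vartheta{2r}|\cdot-x|$. Together with (4.3), this proves the oscillation bound. With $P=P_{s,4s}$ and $\xi=|x-y|/r$, it also gives
$$|Pf(x)-Pf(y)|\le|Pf_1(x)-Pf_1(y)|+\vartheta\big(\tfrac\xi2+C_1\big).$$
For $\xi\le L$, the right-hand side is at most $1-c_1/2$ by (4.4), once $\vartheta$ is fixed small enough. For $\xi\ge L$, it is at most
$$1+\tfrac58\vartheta\xi\le\frac{1+\frac58\vartheta L}{1+\vartheta L}\,(1+\vartheta\xi).\qquad∎$$

Iteration now leads to the required estimate.

**Lemma 4.3.** *There is $\gamma>0$ such that every solution of (4.1) with $|f|\le1$ satisfies*
$$|\nabla\varphi(x,s)|\le C\Big(\frac st\Big)^\gamma\sigma^{-1/2}\min\Big\{1,\frac{d(x)}{\sqrt\sigma}\Big\},\qquad\sigma:=\min\{s,t-s\}.$$

*Proof.* Iterating Lemma 4.2 gives $[\varphi(\cdot,s)]_{\sqrt s}\le C(s/t)^\gamma$. Consequently, the oscillation of $\varphi$ in $B_{\sqrt\sigma}(x)\times[s,s+\sigma]$ is at most $C(s/t)^\gamma$. Indeed, this follows from Lemma 4.2 if $4s\le t$ and from $|\varphi|\le1$ otherwise.

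If $d(x)\ge c\sqrt\sigma$ for a small fixed $c$, we apply the local gradient estimate at the scale $\sqrt\sigma$. If $d(x)<c\sqrt\sigma$, then (4.2) reduces the oscillation at the scale $d(x)$ by the factor $Cd(x)^2/\sigma$, and we apply the gradient estimate at that scale. In both cases, (3.2) bounds the rescaled drift. ∎

### 4.2 Proof of Theorem 1.2

The statements on the weights are contained in Lemma 3.4. Let $(\mu,v)$ and $(\tilde\mu,\tilde v)$ be two solutions, and suppose that the last time up to which they agree is smaller than $T_*$. We translate this time to $0$. By Lemma 3.4, both solutions satisfy (3.1) with the same $A$ and $m_a$, and with $\eta$ as small as we wish. Put
$$\bar u:=u-\tilde u,\qquad\bar v:=v-\tilde v,\qquad N:=\sup_{0\le t\le\theta}|\mu(t)-\tilde\mu(t)|(\overline\Omega).$$
Outside $A$, we have $\bar u_t=\nabla\cdot(\nabla\bar u-\bar u\nabla v-\tilde u\nabla\bar v)$.

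Let $t\le\theta$ and $f\in C_c^\infty(\Omega\setminus A)$ with $|f|\le1$, and let $\varphi$ solve (4.1). We test the equation for $\bar u$ with $\chi_\delta\varphi$ over $(s_0,t)$. In this interval $|\varphi|\le C(f,s_0)d^2$ and $|\nabla\varphi|\le C(f,s_0)d$ near $A$. By (3.2), the terms containing derivatives of $\chi_\delta$ are therefore bounded by a multiple of $\iint_{\{d\le C\delta\}}(u+\tilde u)$, which vanishes as $\delta\searrow0$. Since $\|\bar u(s_0)\|_{L^1}\to0$ as $s_0\searrow0$ by Lemma 3.4,
$$\Big|\int_\Omega\bar u(t)f\Big|\le\int_0^t\int_\Omega g\,|\nabla\bar v|,\qquad g:=\tilde u|\nabla\varphi| .$$

By (3.2) and Lemma 3.2, $\tilde u\le C\eta(s^{-1}+d^{-1/2}s^{-3/4})$. Lemma 4.3 thus gives
$$\|g(s)\|_{L^1}\le C(s/t)^\gamma\sigma^{-1/2},\qquad\|g(s)\|_{L^\infty}\le C\eta\,(s/t)^\gamma\sigma^{-3/4}s^{-3/4}.$$
Applying Lemma 2.1(ii) to $\bar v$ and taking the supremum over $f$, we find
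$$\|\bar u(t)\|_{L^1}\le CN\sqrt\eta\int_0^t\Big(\frac st\Big)^\gamma\sigma^{-5/8}s^{-3/8}\,ds\le CN\sqrt\eta .\tag{4.5}$$
The integral converges at $s=0$ because $\gamma>0$, and it does not depend on $t$.

It remains to compare the weights. For each $a\in A$, fix a radial cutoff $\psi_a$ which equals $1$ near $a$ and vanishes near the other points of $A$. Both solutions are smooth in the support of $\nabla\psi_a$ in a fixed time interval around $0$. By (1.3) and Lemma 2.1(i),
$$\Big|\int\psi_a\,d(\mu-\tilde\mu)(t)\Big|=\Big|\int_0^t\int_\Omega\bar u\,(\Delta\psi_a+\nabla v\cdot\nabla\psi_a)+\tilde u\nabla\bar v\cdot\nabla\psi_a\Big|\le C'\theta N,$$
with $C'$ independent of $\eta$ and $\theta$. Together with (4.5), this gives $N\le C(\sqrt\eta+C'\theta)N$. Choosing first $\eta$ and then $\theta$ small, we get $N=0$. So the solutions agree for a longer time, a contradiction. ∎

## 5 Global existence: proof of Theorem 1.4

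In this section, $(\mu,v)$ is a solution on $[0,T)$ with $T<\infty$, and $A$ is the set of its points $a_i$. We first show that $J$ is integrable up to time $T$ away from $A$. We then restart the solution at time $T$.

### 5.1 Bounding the energy by its dissipation

The inequality we need involves a lower bound for $u$. We obtain one from a functional of the type used in [21].

**Lemma 5.1.** *There is $\beta>0$ such that $\sup_{t<T}\int_\Omega u^{-\beta}<\infty$.*

*Proof.* Fix $q>0$ with $q(\tau-1)^2<4\tau$. For $\delta>0$ let
$$\Phi:=(u+\delta)^{-q}e^{-\kappa v},\qquad\kappa:=\kappa_0e^{t/\tau},\qquad\alpha:=\nabla\log(u+\delta),\qquad\xi:=\frac u{u+\delta}\in[0,1].$$
The choice of $\kappa$ cancels the contribution of the term $-v$ in (1.1), and the source $u$ has a favourable sign. For a cutoff $\zeta(x)$ vanishing near $A$, we therefore have
$$\frac d{dt}\int\zeta^2\Phi\le-\int\zeta^2\Phi\,\mathcal Q+C\int\zeta|\nabla\zeta|\Phi\,(|\alpha|+|\nabla v|),$$
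where
$$\mathcal Q=q(q+1)|\alpha|^2+q\big((1+\tfrac1\tau)\kappa-(q+1)\xi\big)\alpha\cdot\nabla v+\kappa\big(\tfrac\kappa\tau-q\xi\big)|\nabla v|^2 .$$
Our condition on $q$ means $q^2(1+\frac1\tau)^2<4q(q+1)/\tau$. Hence $\mathcal Q$ is uniformly positive definite if $\kappa_0$ is large, and $\frac d{dt}\int\zeta^2\Phi\le C\delta^{-q}\int|\nabla\zeta|^2$.

Since points have zero capacity in the plane, we can let $\zeta\to1$ with $\int|\nabla\zeta|^2\to0$. Letting $\delta\searrow0$ then bounds $\int u^{-q}e^{-\kappa v}$. By Lemma 2.1(i), $\int e^{cv}$ is bounded for some $c>0$, and Hölder's inequality gives the claim. ∎

The next lemma concerns a single time and uses the notation of Subsection 2.2.

**Lemma 5.2.** *Let the solution be classical in $D^4$, and let $P\ge\max\{e^2,1/\ell\}$. Suppose that $\mathcal D\le P$ and that $u+|\nabla u|+|\nabla v|+|p|\le P$ in $\mathcal C$. Suppose also that there is $Z\in H_0^1(D^1)$ with*
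$$0\le Z\le1/u,\qquad Z=1/u\ \text{ in }D^0,\qquad\int|\nabla Z|^2\le P .$$
*Then $|F|\le C(1/\ell+\log^2P)$, with $C$ independent of $P$, $r$ and $\ell$.*

*Proof.* Let $H:=\int U\log_+U$. As $P\ge e^2$, constant factors can be absorbed into powers $P^C$.

*Step 1: the function $h$.* Since $\|p\|_{L^2(D^4)}\le P^C$, the $H^2$ norm of $h$ is at most $P^C$ in the disc halfway between $D^3$ and $D^4$. Interpolating between $L^4$ and $L^q$ with $q=2-1/\log P$ gives
$$\int\phi^2|\nabla h|^2\le C\log^2P.\tag{5.1}$$
Trudinger's inequality and $ab\le a\log_+a+e^b$ give $\int_{D^3}U|\nabla h|\le P^C(1+H)$. Therefore
$$\nabla U-U\nabla z=E:=U\nabla h+U\nabla\log\omega-\omega J,\qquad\|E\|_{L^1(D^3)}\le P^C(1+H)=:\delta^{-1}.\tag{5.2}$$
We enlarge $C$ so that $\delta\le\ell/8$.

*Step 2: at most scales, the local mass is close to $0$ or $8\pi$.* For $y\in\overline{D^2}$ and $s\le\delta$, let $m(y,s):=\int_{D_s(y)}U$. We test (5.2) with $X(x)=(x-y)\psi(|x-y|/s)$, where $\psi$ is a cutoff equal to $1$ in $[0,1]$ and to $0$ in $[2,\infty)$. Symmetrizing as in [17], we get
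$$\int U\,\nabla\cdot X-\frac1{4\pi}\iint U(x)U(x')\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}=-\int E\cdot X .$$
The kernel equals $1$ if $x,x'\in D_s(y)$. Otherwise it is bounded by $Cs/\max\{|x-y|,|x'-y|\}$. Thus
$$\Big|2m-\frac{m^2}{4\pi}\Big|\le C\int_{|x-y|>s}U(x)\frac s{|x-y|}\,dx+\frac{2s}\delta .$$
Integrating against $ds/s$, we obtain
$$\int_0^\delta m(y,s)\,|8\pi-m(y,s)|\,\frac{ds}s\le C_2,\tag{5.3}$$
where $C_2$ depends only on $M$.

*Step 3: the concentration scale.* For $y\in D^3$ and a small $\varepsilon\in(0,1)$, let $\lambda(y)$ be the largest $s\le\min\{\delta,\operatorname{dist}(y,\partial D^3)\}$ with $\int_{D_s(y)}U\le\varepsilon$. Extended by zero, $\lambda$ is $1$-Lipschitz. The Sobolev inequality and (5.2) give
$$\|\lambda U\|_{L^2}\le C\int|\nabla(\lambda U)|\le C+C\int\lambda U|\nabla z| .$$
Let $\mathcal M$ be the maximal operator. We apply Hedberg's inequality [8], $\int g(x)|x-y|^{-1}dx\le C(\|g\|_{L^1}\mathcal Mg(y))^{1/2}$, to the restriction of $U$ to $D_{\lambda(y)/2}(y)$. As $\lambda\ge\lambda(y)/2$ in that disc,
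$$\lambda|\nabla z|\le C+C\big(\varepsilon\lambda\,\mathcal M(\lambda U)\big)^{1/2}.$$
Hence $\int\lambda U|\nabla z|\le C+C\sqrt\varepsilon\,\|\lambda U\|_{L^2}$. We fix $\varepsilon$ so small that the last term can be absorbed, and conclude
$$\int U\log_+(U\lambda^2)\le\|\lambda U\|_{L^2}^2\le C.\tag{5.4}$$

By (5.3), both $\int_0^\lambda m\frac{ds}s$ and $\int_\lambda^\delta|m-8\pi|\frac{ds}s$ are bounded. Therefore
$$z(y)=\frac1{2\pi}\int_0^\delta m(y,s)\frac{ds}s+O\big(\log\tfrac1\delta\big)=4\log\frac1{\lambda(y)}+O\big(\log\tfrac1\delta\big)\qquad\text{in }D^2.\tag{5.5}$$

*Step 4: the negative part.* We claim that
$$\int_{D^2}U\log_-(U\lambda^2)\le C\log\tfrac1\delta .\tag{5.6}$$
By (5.3), there is $\kappa\in(0,1)$, depending only on $M$, such that
$$m(y,\kappa\delta)\le8\pi+\tfrac\varepsilon4\quad\text{always},\qquad m\big(y,\lambda(y)/\kappa\big)\ge8\pi-\tfrac\varepsilon4\quad\text{if }\lambda(y)\le\kappa\delta .$$
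Each point of $K:=\{y\in\overline{D^2}:\lambda(y)\le\kappa^2\delta\}$ has mass at least $\varepsilon$ within distance $\delta$. So $K$ is a union of at most $C$ compact sets $K_i$ of diameter at most $\kappa\delta/2$. Let $\lambda_i=\lambda(y_i)$ be the minimum of $\lambda$ over $K_i$. Then
$$\lambda(y)\ge\tfrac\kappa2|y-y_i|\qquad\text{for }y\in K_i.\tag{5.7}$$
This is clear if $|y-y_i|\le2\lambda_i/\kappa$. Otherwise $D_{|y-y_i|/2}(y)$ lies in $D_{\kappa\delta}(y_i)\setminus D_{\lambda_i/\kappa}(y_i)$, which has mass at most $\varepsilon/2$.

Let $R_i$ be the largest $s\le\delta$ with $m(y_i,s)\le8\pi$. Fubini's theorem and (5.3) give
$$\int_{D_{R_i}(y_i)}U\log_+\frac{|y-y_i|}{\lambda_i}+\int_{D_\delta(y_i)\setminus D_{R_i}(y_i)}U\log\frac\delta{|y-y_i|}\le\int_{\lambda_i}^\delta|m(y_i,s)-8\pi|\frac{ds}s\le C.\tag{5.8}$$
We now use $U\log_-(U\lambda^2)\le g+U\log_+\frac1{g\lambda^2}$, which holds for any $g>0$. In $K_i\cap D_{R_i}(y_i)$ we take $g=\lambda_i^{-2}(1+|y-y_i|/\lambda_i)^{-3}$ and use $\lambda\ge\lambda_i$ and (5.8). In the rest of $K_i$ we take $g=1$ and use (5.7) and (5.8). Outside $K$ we take $g=1$ and use $\lambda\ge\kappa^2\delta$. This proves (5.6).

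Combining (2.3), (5.1) and (5.4)–(5.6), we arrive at
$$|F|\le C\big(1/\ell+\log^2P+\log(1+H)\big).\tag{5.9}$$
If $\lambda(y)<\delta$, Jensen's inequality gives $H\ge\varepsilon\log\frac\varepsilon{\pi\lambda(y)^2}$. So (5.5) also shows that
$$\sup_{D^2}v\le P^C+CH.\tag{5.10}$$

*Step 5: $H\le P^C$.* Let $f:=\int\phi^2|\nabla v|^2$. Testing $-\Delta v=U-\omega p$ with $\phi^2v$ gives $f=\int\phi^2Uv+O(P^C)$, and hence $F=H-\frac f2+O(P^C)$. By (5.9),
$$H\le\tfrac f2+P^C+C\log(1+H).\tag{5.11}$$
We estimate $f$ in three regions, using $\nabla v=\nabla\log u+J/u$ and a parameter $\sigma\in(0,1]$. The collar contributes at most $P^C$.

In $\{u>1\}$, testing with $\phi^2\log_+u$ gives
$$\int_{\{u>1\}}\phi^2|\nabla v|^2\le H+P^C+\sqrt{Pf}.$$

In $D^0\cap\{\sigma\le u\le1\}$, we have $|\nabla\log u|\le|\nabla Z|$. This region therefore contributes at most $2P+2P/\sigma$.

For $D^0\cap\{u<\sigma\}$, we test with $\chi^2v$, where $\chi:=\min\{1,\sigma Z\}$. Since $\chi^2U\le2$, (5.10) yields
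$$\int\chi^2|\nabla v|^2\le2\int\chi^2v\,(U+\omega|p|)+4\int v^2|\nabla\chi|^2\le P^C(1+\sigma^2H^2).$$

With $\sigma=(1+H)^{-2/3}$, we obtain $f\le H+\sqrt{Pf}+P^C(1+H)^{2/3}$. By (5.11), this implies first $f\le P^C(1+H)^{2/3}$ and then $H\le P^C$. The lemma follows from (5.9). ∎

### 5.2 Integrability of the flux

We first bound the flux in a disc whose rim carries little mass.

**Lemma 5.3.** *Let $I=(s,t)\subset(0,T)$ with $|I|\le\ell^2$, and let $D_{r+\ell}(x_0)$ be a disc in a chart which does not meet $A$. Suppose that, at all times in $I$, the mass in $D_\ell(y)$ is at most $\varepsilon_0$ whenever $|y-x_0|=r$. Then, with the discs $D^j$ centred at $x_0$,*
$$\int_I\int_{D^1}|J|\le C\ell^{-1/2}|I|^{1/3}.$$

*Proof.* Lemma 2.2 applies in the collar at time $t'\in I$ with a radius comparable to $\sqrt{t'-s}$. By interpolation with Lemma 2.1(i), the right-hand side of (2.2) is at most $C\ell^{-2}(t'-s)^{-1/2}$. Subtracting its primitive from $F$, we obtain a function $\tilde F$ with
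$$\tilde F'\le-\tfrac12\mathcal D,\qquad|\tilde F-F|\le C/\ell .$$

*Step 1.* Let $I'\subset I$ be an interval of length $\rho^2$, at distance at least $\rho^2$ from $s$, with $\int_{I'}\mathcal D\le2$. We claim that
$$|\tilde F|\le C\big(1/\ell+\log^2\tfrac1\rho\big)\quad\text{at some time in }I'.\tag{5.12}$$
The function $y:=1/u$ satisfies
$$\omega(y^2)_t=\Delta(y^2)-6|\nabla y|^2-\nabla\cdot(y^2\nabla v)+3y^2\Delta v,\qquad\Delta v\le\omega p .$$
Let $\zeta$ be a space-time cutoff which vanishes near $\partial D^1$ and at the left endpoint of $I'$, and which equals $1$ in $D^0$ during the second half of $I'$. We can arrange that $|\zeta_t|+|\nabla\zeta|^2\le C\rho^{-2}$ and that $\nabla\zeta$ is supported in the collar, where $|\nabla v|\le C/\rho$.

Put $Z:=\zeta^ky$ with $k\ge\max\{2,4/\beta\}$. Testing with $\zeta^{2k}$ gives
$$\frac d{dt}\int\omega Z^2+c\int|\nabla Z|^2\le C\int|p|Z^2+C\rho^{-2}\int Z^{2-2/k}y^{2/k}.$$
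The first integral on the right is at most $C\|p\|_{L^2(D^1)}\|Z\|_{L^2}\|\nabla Z\|_{L^2}$. By Lemma 5.1 and the Sobolev inequality, the second is at most $C\|\nabla Z\|_{L^2}^{2-2/k}$. Hence
$$\frac d{dt}\int\omega Z^2+c\int|\nabla Z|^2\le C\|p\|_{L^2(D^1)}^2\int\omega Z^2+C\rho^{-2k}.$$
Since $\int_{I'}\|p\|_{L^2(D^1)}^2\le C$, Gronwall's lemma gives $\int_{I'}\int|\nabla Z|^2\le C\rho^{2-2k}$. At some time in the second half of $I'$, Lemma 5.2 thus applies with $P=C\rho^{-2k}$. This proves (5.12).

*Step 2.* Let $t'\in I$ and $\varsigma:=\operatorname{dist}(t',\partial I)$. Starting at $t'$, we place consecutive intervals $I_j$ of lengths $\varsigma/(4j^2)$, $j\ge1$. We go forward in time if $\tilde F(t')\le0$ and backward otherwise, so that $|\tilde F|$ increases along the way.

These intervals stay at distance at least $\varsigma/2$ from $\partial I$, where $\tilde F$ is bounded. So there is a first $j$ for which $\tilde F$ varies by at most $1$ in $I_j$. In this interval $|\tilde F|\ge|\tilde F(t')|+j-1$, and (5.12) applies. As $C\log^2j-j$ is bounded above, we conclude
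$$|\tilde F(t')|\le C\big(1/\ell+\log^2\tfrac4\varsigma\big).$$

*Step 3.* We decompose $I$ dyadically towards its endpoints. For a piece $I''$, Step 2 gives
$$\int_{I''}\int_{D^1}|J|\le C\Big(|I''|\int_{I''}\mathcal D\Big)^{1/2}\le C|I''|^{1/2}\Big(\ell^{-1/2}+\log\frac4{|I''|}\Big).$$
Summation completes the proof. ∎

A bootstrap argument removes the assumption on the rim.

**Lemma 5.4.** *We have $J\in L^1(K\times(0,T))$ for every compact $K\subset\overline\Omega\setminus A$.*

*Proof.* Let $\overline{D_R(0)}$ be a disc in a chart which does not meet $A$, and put $\varrho(x):=R-|x|$. Fix an integer $n\ge\max\{2,4M/\varepsilon_0\}$ and let $\eta:=\varepsilon_0/(128n)$. For $T'<T$, we say that $\mathcal P(c)$ holds if
$$\int_s^t\int_{D_{\varrho(x)/8}(x)}|J|\le\eta\varrho(x)\quad\text{whenever }x\in D_R(0),\ 0\le s<t\le T',\ t-s\le c\varrho(x)^5 .$$
As $J$ is bounded up to time $T'$, this is true for some $c>0$. We show that $\mathcal P(c)$ implies $\mathcal P(2c)$ for all $c\le c_1$, where $c_1$ does not depend on $T'$.

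Fix $x$, write $\varrho=\varrho(x)$ and $\ell:=\varrho/(16n)$, and let $t-s\le c(\varrho/2)^5$. Divide $D_{\varrho/2}(x)\setminus D_{\varrho/4}(x)$ into $n$ annuli of width $4\ell$. At time $s$, one of them has mass at most $\varepsilon_0/2$. If $y$ lies on its middle circle, then $\varrho/2\le\varrho(y)\le2\varrho$ and $D_{2\ell}(y)\subset D_{\varrho(y)/8}(y)$. Using a cutoff with gradient at most $2/\ell$, we see from $\mathcal P(c)$ that the mass in $D_\ell(y)$ stays below
$$\frac{\varepsilon_0}2+\frac2\ell\cdot2\eta\varrho=\varepsilon_0\qquad\text{during }(s,t).$$
For small $c_1$ we also have $t-s\le\ell^2$. Lemma 5.3 therefore bounds the flux in $D_{\varrho/8}(x)\times(s,t)$ by $Cc^{1/3}\varrho^{7/6}$.

An interval of length $2c\varrho^5$ consists of $64$ such intervals. So $\mathcal P(2c)$ holds if $c_1$ is small. Consequently $\mathcal P(c_1)$ holds for every $T'<T$, and the case $x=0$ gives the claim. ∎

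This determines the state at time $T$.

**Lemma 5.5.** *As $t\nearrow T$, $\mu(t)$ converges weakly to a measure*
$$\mu(T)=u(T)\,dx+\sum_{a\in A'}m_a\delta_a,$$
*where $A'\supset A$ is finite and $m_a\ge m_*(a)$ for $a\in A'$. Outside $A'$, the pair $(u,v)$ is smooth up to $t=T$.*

*Proof.* By (1.3) and Lemma 5.4, $\int\psi\,d\mu(t)$ converges for all $\psi\in C^1(\overline\Omega)$ that are constant near each point of $A$. These functions are dense in $C^0(\overline\Omega)$, so the weak limit exists.

Let $A'$ consist of $A$ and the finitely many points with $\mu(T)(\{x\})\ge\varepsilon_0$. Every other point has a neighbourhood with mass at most $\varepsilon_0$ for $t$ near $T$. There Lemma 2.2 and parabolic regularity give smoothness up to time $T$. The bound for $m_a$ follows from Lemma 3.4 if $a\in A$, and from Lemma 2.3 otherwise. ∎

### 5.3 Restarting the solution

**Lemma 5.6.** *The solution extends to $[0,T+\theta)$ for some $\theta>0$.*

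*Proof.* We now write $A$ for the set $A'$, and we define $d$ and $\chi_\delta$ with respect to it. Let $V$ be the potential with initial value $v_0$ whose source is $\mu$ before time $T$ and $\sum m_a\delta_a$ afterwards. For small $\delta>0$ and $t>T$, consider the Neumann problem for
$$\partial_tu_\delta=\nabla\cdot\big(\nabla u_\delta-u_\delta(\chi_\delta\nabla V+\nabla w_\delta)\big),\qquad\tau\partial_tw_\delta=\Delta w_\delta-w_\delta+u_\delta,$$
with $u_\delta(T)=\chi_\delta u(T)$ and $w_\delta(T)=0$. The extra drift is bounded and tangential. So a classical solution exists as long as $u_\delta$ stays bounded.

The function $v_\delta:=V+w_\delta$ is a potential. Extended by $(u,v)$ for $t<T$, the pair $(u_\delta,v_\delta)$ solves (1.1) where $\chi_\delta=1$. By parabolic regularity, it is smooth there across $t=T$.

Let $\eta_0\le\varepsilon_0$ be as in Section 3. Choose $R\le R_0$ much smaller than the distances between points of $A$, and such that $\int_{B_{8R}(y)}u(T)\le\eta_0/4$ for all $y$. Let $[T,T+\theta_\delta)$ be the maximal subinterval of $[T,T+1)$ in which
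$$\int_{B_R(y)}u_\delta\le\eta_0\qquad\text{for all }y .$$
In this interval $u_\delta$ is bounded for fixed $\delta$, by Lemma 2.2 with $b=\chi_\delta\nabla V$ and a small radius. Lemma 2.2 also applies to cylinders that cross $t=T$ away from $A$, because $u$ is bounded there before time $T$. Thus, on each compact subset of $\overline\Omega\setminus A$, all derivatives of $(u_\delta,v_\delta)$ are bounded in $[T,T+\theta_\delta)$, uniformly for small $\delta$.

For every $y$, there is a cutoff which equals $1$ in $B_R(y)$, is supported in $B_{8R}(y)$, and has a gradient of size at most $C/R$ supported in $\{d\ge R\}$. Indeed, we centre it at $y$ if $d(y)\ge3R$, and at the nearest point of $A$ otherwise. It follows that
$$\int_{B_R(y)}u_\delta(t)\le\frac{\eta_0}4+C(R)(t-T).$$
Hence $\theta_\delta>\theta$ for some $\theta\in(0,R^2]$ independent of $\delta$.

Along a subsequence, $(u_\delta,v_\delta)$ converges smoothly outside $A$ to a classical solution $(u,v)$. If $\psi$ is constant near each point of $A$, then $\int\psi u_\delta(t)$ converges uniformly in $t$, and the limit satisfies the balance (1.3). Therefore
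$$u_\delta(t)\,dx\rightharpoonup u(t)\,dx+\sum_{a\in A}n_a(t)\delta_a,\qquad n_a\ge0,\quad n_a(T)=0,$$
and the limit is weakly continuous in $t$. We set $\mu(t):=u(t)\,dx+\sum(m_a+n_a(t))\delta_a$. Then $v$ is the potential of $\mu$.

All requirements of Definition 1.1 now hold, except possibly right-continuity of the weights. Since (3.1) holds with $\eta=\eta_0$, Lemma 3.3 and $n_a\ge0$ show that the weights are nondecreasing in $[T,T+\theta]$. They are also upper semicontinuous, and hence right-continuous. ∎

*Proof of Theorem 1.4.* Let $T_*$ be the supremum of all $T$ for which a solution exists on $[0,T)$. It is positive by classical local existence. By Theorem 1.2, these solutions agree where they are both defined, and each has at most $M/(4\pi)$ point masses. They therefore define a solution on $[0,T_*)$. Lemma 5.6 shows that $T_*=\infty$. ∎

## 6 Finite dissipation and resting masses: proof of Theorem 1.5

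*Proof of (i).* Let $T\ge0$, and take $\theta$ as in Lemma 3.4. By (3.2) and Lemma 3.2, $|J|\le C(1+d^{-3/2})$ locally uniformly in $(T,T+\theta)$. So $J$ is locally bounded in time with values in $L^{5/4}(\Omega)$. Replacing $\psi$ near each $a\in A$ by $\psi(a)+\chi_\sigma(\psi-\psi(a))$ and letting $\sigma\searrow0$, we extend (1.3) to all $\psi\in C^1(\overline\Omega)$.

For $T<t_1<t<T+\theta$, differentiating the formula for $v$ now gives
$$v_t(t)=\partial_te^{(t-t_1)(\Delta-1)/\tau}v(t_1)+\int G(t-t_1,\cdot,y)\,d\mu(t_1)(y)+\int_{t_1}^t\int_\Omega\nabla_yG(t-s,\cdot,y)\cdot J(y,s)\,dy\,ds .$$
The first two terms are smooth. The $L^2$ norm of the last is at most $C\int_{t_1}^t(t-s)^{-4/5}\|J(s)\|_{L^{5/4}}\,ds$.

The complement of the union of all intervals $(T,T+\theta)$ is closed, and each of its points is isolated from the right. It is therefore countable.

*Proof of (ii).* Put $m(t):=\mu(t)(\{a(t)\})$. For almost every $t$,
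$$\int\psi\,d\mu(t)=\int_\Omega(\psi-\Delta\psi)v(t)+\tau\int_\Omega\psi v_t(t)\qquad\text{for all }\psi\in C^2(\overline\Omega)\text{ with }\partial_\nu\psi=0.\tag{6.1}$$
Suppose that $a$ is not constant. Then there is a time $t$ at which $a'(t)\ne0$, (6.1) holds, $v$ is differentiable in $L^2(\Omega)$, and $\|v_t\|_{L^2}$ has a Lebesgue point. Let $h\searrow0$ along a sequence for which (6.1) holds at $t+h$ and $\|v_t(t+h)\|_{L^2}$ stays bounded.

The radius $r:=\frac12|a(t+h)-a(t)|$ is comparable to $h$. Take a cutoff $\psi$ supported in $B_r(a(t))$ with $\psi(a(t))=1$, $\partial_\nu\psi=0$ and $|\nabla^2\psi|\le Cr^{-2}$; see [9, Section 2.2]. By (6.1),
$$\Big|\int\psi\,d\big(\mu(t+h)-\mu(t)\big)\Big|\le\frac Cr\|v(t+h)-v(t)\|_{L^2(B_r(a(t)))}+Cr\le C\|v_t(t)\|_{L^2(B_r(a(t)))}+o(1)\to0 .$$
On the other hand, $\int\psi\,d\mu(t)\ge m(t)>0$. Since $\psi(a(t+h))=0$, weak continuity of $\mu$ and right-continuity of $m$ give
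$$\limsup_{h\searrow0}\int\psi\,d\mu(t+h)\le\mu(t)\big(\overline{B_R(a(t))}\big)-m(t)\qquad\text{for every }R>0 .$$
The right-hand side tends to $0$ as $R\searrow0$, a contradiction. ∎
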